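\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\vp{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\W{\mathcal{W}}

\title{String susceptibility of height models on random planar triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the string susceptibility exponent of a height model on random planar triangulations, with any finite target graph and any positive weights, exists and equals $0$ or $\pm1/m$ for an integer $m\ge2$. The reason is that the critical domain walls always form Dynkin or affine Dynkin diagrams, which we deduce from a matrix Wiener--Hopf equation. We also show that all these exponents and diagrams occur.
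\end{abstract}

\section{Introduction}
\subsection{Height models on random triangulations and their gaskets}

Spin systems on random triangulations are discrete models of two-dimensional gravity coupled to matter. Their most basic invariant is the string susceptibility exponent $\gamma$, which describes the singularity of the partition function. For unitary matter, $\gamma$ is expected to be quantised. By \cite{FQS84}, the possible central charges below $1$ are $1-6/(m(m+1))$ with $m\ge2$, and the formula of \cite{KPZ88} turns them into $\gamma=-1/m$. Central charge $1$ should give $\gamma=0$ with logarithmic corrections. A coarse-graining argument of Durhuus \cite{Dur94} predicts that the only positive values are $1/m$. The models which should produce all the non-positive values are the height models of Pasquier \cite{Pas87}, placed on random triangulations by Kostov \cite{Kos89,Kos92}. These predictions rest on continuum or scaling assumptions, and to our knowledge they have only been confirmed for particular solvable models. We prove them for all height models, whatever the target graph and the weights.

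A triangulation is a rooted planar map whose faces have degree three, with loops and multiple edges allowed. Let $G$ be a finite connected simple graph with at least one edge. Its vertices are called colours, and we write $x\sim y$ for adjacent colours. A \emph{height model} is given by $G$, by weights $\lambda_x>0$ and $g_x\ge0$ for each colour, and by weights $h_{xy}>0$ for each ordered pair $x\sim y$. The weight of a triangulation with coloured vertices is the product of
\begin{itemize}
\item a factor $u\lambda_x$ for each vertex of colour $x$;
\item a factor $g_x$ for each face with corners $x,x,x$;
\item a factor $h_{xy}$ for each face with corners $x,x,y$, where $x\sim y$.
\end{itemize}
All other faces are forbidden. Let $Z(u)$ be the total weight of coloured triangulations, let $u_c$ be the radius of convergence of $Z$, and let $\chi=Z'$ be the \emph{string susceptibility}. A star always denotes the value at $u_c$, so that for instance $\chi^*=\chi(u_c)\in(0,\infty]$.

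For $\ell\ge1$, let $W^{(\ell)}_x(u)$ be the partition function obtained when the root face has degree $\ell$, carries no weight and is only incident to vertices of colour $x$. We set $W^{(0)}_x=u\lambda_x$. The gasket of such a configuration is the cluster of colour $x$ which contains the boundary. As in \cite{BBG12a,BBG12b}, an inner face of degree $k$ of the gasket either is a triangle of the configuration, or is filled with a ring of $k$ triangles $xxy$ and $l\ge0$ triangles $xyy$ surrounding a configuration of boundary colour $y$ and perimeter $l$. Let $\W^{(\ell)}(t,{\bf q})$ count the rooted planar maps of perimeter $\ell$, with weight $t$ per vertex and $q_k$ per inner face of degree $k$. Then
\begin{equation}\label{gasket}
W_x^{(\ell)}=\W^{(\ell)}(u\lambda_x,{\bf q}^x),\qquad q^x_k=g_x{\bf 1}_{k=3}+\sum_{y\sim x}\sum_{l\ge0}\binom{k+l-1}{l}h_{xy}^kh_{yx}^l\,W_y^{(l)}.
\end{equation}

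\subsection{Main results}

We write $F\lesssim F'$ if $F\le CF'$ for a constant $C$ depending on the model, and $F\asymp F'$ if the reverse bound also holds. Estimates involving $u$ are understood for $u<u_c$ close enough to $u_c$.

\begin{theorem}\label{th gamma}
For every height model, one of the following holds.
\begin{enumerate}
\item[(i)] $\chi^*<\infty$ and $\chi^*-\chi(u)\asymp(u_c-u)^{-\gamma}$, with $\gamma\in\{-\frac12,-\frac13,-\frac14,\ldots\}$.
\item[(ii)] $\chi(u)\asymp(u_c-u)^{-\gamma}$, with $\gamma\in\{\frac12,\frac13,\frac14,\ldots\}$.
\item[(iii)] Either $\chi^*-\chi(u)\asymp1/|\log(u_c-u)|$ or $\chi(u)\asymp|\log(u_c-u)|$. We then set $\gamma=0$.
\end{enumerate}
\end{theorem}

This will follow from a classification of the gaskets. We shall see that $c^*_x=\lim_{\ell}W^{(\ell)}_x(u_c)^{1/\ell}$ exists and that $h_{xy}c_x^*+h_{yx}c_y^*\le1$ when $x\sim y$. The edge $\{x,y\}$ is called \emph{critical} if equality holds. The \emph{critical components} are the connected components which remain when the non-critical edges of $G$ are erased. Single vertices count as components.

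The Dynkin diagrams $\mathsf A_k,\mathsf D_k,\mathsf E_6,\mathsf E_7,\mathsf E_8$ have Coxeter numbers $k+1$, $2k-2$, $12$, $18$, $30$. For such a diagram $H$, let $b_H$ be the inverse of its Coxeter number. For the affine diagrams $\widetilde{\mathsf A}_k$ ($k\ge2$), $\widetilde{\mathsf D}_k$, $\widetilde{\mathsf E}_k$, set $b_H=0$. By \cite{Smi70}, these are exactly the connected simple graphs whose adjacency matrix has spectral radius at most $2$. This spectral radius is $2\cos(\pi b_H)$, and each of these graphs is a tree or a cycle.

\begin{theorem}\label{th ADE}
Every critical component $H$ of a height model is a Dynkin or an affine diagram. There exist $a_H\in\{2-b_H,2+b_H\}$ and $k_H\in\{0,1\}$, with $k_H=0$ unless $H$ is affine, such that for all $x\in H$ and some $C_x>0$,
$$
W_x^{(\ell)}(u_c)\mathop{\sim}_{\ell\to\infty}C_x\,(c_x^*)^\ell\,\frac{(\log\ell)^{k_H}}{\ell^{a_H}}.
$$
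If $H$ is a cycle, then the product of the ratios $h_{xy}/h_{yx}$ along it equals $1$.
\end{theorem}

The two results are linked as follows. Case (iii) occurs if and only if some critical component is affine. Otherwise, let $m_H=(a_H-b_H)/(2b_H)$. This is the Coxeter number of $H$ if $a_H>2$, and the Coxeter number minus one if $a_H<2$. With $m=\max_Hm_H$, we shall prove that
\begin{equation}\label{gamma m}
\gamma=-\frac1m\quad\text{if }\chi^*<\infty,\qquad\qquad\gamma=\frac1{m+1}\quad\text{if }\chi^*=\infty.
\end{equation}
Neither list can be shortened.

\begin{theorem}\label{th examples}
Every $\gamma\in\{0,\pm\frac12,\pm\frac13,\ldots\}$ is the exponent of some height model. Every affine diagram, and every Dynkin diagram $H$ with either value of $a_H$, is a critical component of some height model.
\end{theorem}

\subsection{Applications and related works}

Consider a nearest-neighbour spin system with a symmetric interaction matrix $J_{xy}\ge0$ such that $J_{xx}>0$. If the graph $\{x\neq y:J_{xy}>0\}$ is connected and has no triangle, this is a height model, with $g_x=J_{xx}^{3/2}$ and $h_{xy}=J_{xx}^{1/2}J_{xy}$. Our theorems thus apply, at all temperatures and in all external fields, to the Ising model, to Widom--Rowlinson models (where $G$ is a star), and to Lipschitz functions with values in $\{1,\ldots,k\}$ or in $\Z/k\Z$ with $k\ge4$. For example, in the symmetric Widom--Rowlinson model with at least five species no edge can be critical, so that $\gamma\in\{-\frac12,\frac13,\frac12\}$. We do not treat faces with three different colours. Note also that Theorem \ref{th gamma} concerns the function $\chi$ and not its individual coefficients.

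The closest work is that of Kostov \cite{Kos89,Kos92,Kos95}, to whom the exponents $2\pm b_H$ are due. He takes for $G$ a Dynkin or affine diagram, with vertex weights given by its Perron vector, and solves the saddle point equations of a matrix model in the continuum limit. In Theorem \ref{th ADE} the diagram is a conclusion. Moreover, the higher multicritical branches in Equation (59) of \cite{Kos95} are shown not to occur in height models with non-negative weights.

For the Ising model, solved in \cite{BK87}, rigorous exponents come from algebraic generating functions \cite{BBM11,AM22,Tok25}. The same holds for the three-state Potts model \cite{BMN25}. The gasket approach was developed for the $O(n)$ model and a two-colour version of it in \cite{BBG12a,BBG12b}, and the phase diagram of the rigid model was justified in \cite{Bud18}. The exact solution \cite{GK89} of the critical fully packed model was established in \cite{BDS25,DHPW25}. Kammerer \cite{Kam24} treats the critical gasket equation of the rigid $O(2)$ model by combining a Wiener--Hopf argument with positivity. Section \ref{sec ADE} uses these two ingredients in a matrix setting, where we have no explicit solution. A link between nested loops and walks on $\Z^2$, close to the one in Section \ref{sec pointed}, appears in \cite{Bud20}.

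Positive exponents were obtained in \cite{DDSW90} by letting surfaces touch, and the relation between the two values in \eqref{gamma m} is the one predicted in \cite{Dur94}. Duplantier and Guitter \cite{DG26} recently derived it for the rigid $O(n)$ model on stuffed quadrangulations from an exact substitution. Our examples live on ordinary triangulations, and the proof uses no such substitution.

\subsection{Outline}
Section \ref{sec tools} derives two linear equations from \eqref{gasket}. The first is of Wiener--Hopf type and holds at $u_c$, and the second describes the derivative in $u$. Theorems \ref{th gamma} and \ref{th ADE} are proved in Section \ref{sec proofs}. Section \ref{sec examples} constructs the models required for Theorem \ref{th examples}.

\section{Two linear equations}\label{sec tools}
\subsection{Boltzmann maps}
Given $S$ and $R$, write $r=\sqrt R$, $c=S+2r$, $X(z)=S+r(z+1/z)$ and $P_\ell(j)=[z^j]X(z)^\ell$. Let $S,R$ be the power series in $t,{\bf q}$, with non-negative coefficients and no constant term, defined by
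\begin{equation}\label{RS}
S=\sum_{k\ge1}q_kP_{k-1}(0),\qquad R=t+\sum_{k\ge1}q_k\,rP_{k-1}(1).
\end{equation}
We use three classical identities of formal power series. The first is
\begin{equation}\label{moments}
\W^{(\ell)}=\int s^\ell\,\nu(ds),\qquad\nu(ds)=\frac{M(s)}{2\pi}\sqrt{4R-(s-S)^2}\,{\bf 1}_{|s-S|\le2r}\,ds,
\end{equation}
where the integral is taken term by term and
$$
M(s)=1-\sum_{k\ge2}q_k\sum_{i=0}^{k-2}s^iP_{k-2-i}(0)=1-[z^0]\frac{Q(s)-Q(X(z))}{s-X(z)},\qquad Q(s)=\sum_{k\ge1}q_ks^{k-1}.
$$
This is the formula for the moments in Section 1.2 of \cite{BG12}, since Motzkin paths are counted by the moments of the semicircle law. The weight $t$ is restored by Euler's formula. The other two identities count pointed discs and annuli (see Chapter 2 of \cite{Bou19} or Chapter 3 of \cite{Eyn16}):
\begin{equation}\label{derivatives}
\partial_t\W^{(\ell)}=P_\ell(0),\qquad k\,\partial_{q_k}\W^{(\ell)}=\sum_{j\ge1}jP_\ell(j)P_k(j).
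\end{equation}

Let $Q_i=[z^i]Q'(X(z))$. Integrations by parts on the unit circle give $[z^1]Q(X)=r(Q_0-Q_2)$ and $1-M(c)=Q_0+Q_1$. Hence the Jacobian matrix in $(S,R)$ of the right-hand side of \eqref{RS} is
\begin{equation}\label{jacobian}
\begin{pmatrix}Q_0&Q_1/r\\ rQ_1&Q_0\end{pmatrix},\quad\text{with spectral radius $1-M(c)$ and left Perron vector $(1,1/r)$.}
\end{equation}
We add an index $x$ to these objects when $t=u\lambda_x$ and ${\bf q}={\bf q}^x(u)$. Both $S_x$ and $r_x$ increase with $u$. They are positive, since $S_x\ge q_1^x>0$ and $\partial_uR_x\ge\lambda_x$. We set $\kappa_{xy}=h_{xy}c_x+h_{yx}c_y$.

\begin{lemma}\label{basic}
For each $\ell\ge1$, the series $W_x^{(\ell)}$ has radius of convergence $u_c\in(0,\infty)$, and $\partial_uW_x^{(\ell)}\asymp\chi$ with constants depending on $\ell$. For $0<u\le u_c$, all the above series converge, $\nu_x$ is a positive measure, $(W_x^{(\ell)})^{1/\ell}\to c_x$, $M_x(c_x)\ge0$ and $\kappa_{xy}\le1$. In particular, $Z^*<\infty$.
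\end{lemma}

\begin{proof}
Write $\preceq$ for the coefficientwise order. Every face has a monochromatic side, and opening a monochromatic root edge creates a boundary of length two. Hence
\begin{equation}\label{Z W}
\tfrac13Z\preceq\sum_xW_x^{(2)}\preceq Z+\sum_x(u\lambda_x)^2.
\end{equation}
Taking a cycle as the gasket gives $W_x^{(\ell)}\succeq(u\lambda_x)^\ell q_\ell^x\succeq(u\lambda_xh_{xy})^\ell h_{yx}^lW_y^{(l)}$ for $x\sim y$. Since $G$ is connected, the radii coincide and the derivatives are comparable on $[u_c/2,u_c)$. The number of triangulations grows exponentially, so $u_c>0$.

Let $u<u_c$. Since $\lambda_xP^x_\ell(0)\le\partial_uW_x^{(\ell)}$, both $S_x$ and $R_x$ are finite. Differentiating \eqref{RS} in $t$ and using \eqref{jacobian}, we get $M_x(c_x)\,\partial_tc=1/r$, so that $M_x(c_x)>0$. Thus \eqref{moments} converges absolutely, and $\nu_x$ is positive with support $[c_x-4r_x,c_x]\subset(-c_x,c_x]$. It follows that $(W_x^{(\ell)})^{1/\ell}\to c_x$. We also have $P^x_\ell(0)^{1/\ell}\to c_x$. Therefore the finiteness of
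$$
S_x\ge\sum_{k\ge1,\,l\ge0}\binom{k+l-1}{l}h_{xy}^kh_{yx}^lP^x_{k-1}(0)W_y^{(l)}
$$
forces $\kappa_{xy}\le1$. So $c_x$ is bounded, and $u_c<\infty$ because $R_x\ge u\lambda_x$. The statements at $u_c$ follow by monotone convergence, since $W_x^{(\ell)}\le u\lambda_xc_x^\ell$.
\end{proof}

\subsection{The Wiener--Hopf equation}
In this subsection $u=u_c$. For $\sigma,\tau\in[0,1]$ and $x\sim y$, define
$$
\mu_x(\sigma)=R_xM_x(c_x-4r_x\sigma),\qquad\alpha_{xy}=\frac{h_{yx}r_y}{h_{xy}r_x},\qquad\zeta_{xy}(\tau)=\frac{1-\kappa_{xy}}{4h_{xy}r_x}+\alpha_{xy}\tau.
$$
The function $\mu_x$ is continuous and non-negative. In the variable $\sigma$, the measure $\nu_x$, of mass $u_c\lambda_x$, has density $\frac8\pi\mu_x(\sigma)\sqrt{\sigma(1-\sigma)}$.

\begin{proposition}
For every colour $x$ and all $\sigma\in(0,1]$, with $\zeta=\zeta_{xy}(\tau)$,
\begin{equation}\label{WH}
\frac{\mu_x(\sigma)-\mu_x(0)}{\sigma}=4g_xr_x^3+\frac1{2\pi}\sum_{y\sim x}\int_0^1\frac{\mu_y(\tau)\sqrt{\tau(1-\tau)}}{(\sigma+\zeta)\,\zeta^{3/2}(1+\zeta)^{1/2}}\,d\tau.
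\end{equation}
\end{proposition}

\begin{proof}
By \eqref{gasket} and \eqref{moments},
\begin{equation}\label{Q}
Q_x(s)=g_xs^2+\sum_{y\sim x}\int\frac{h_{xy}\,\nu_y(ds')}{1-h_{xy}s-h_{yx}s'}.
\end{equation}
For $s=c_x-4r_x\sigma$ and $s'=c_y-4r_y\tau$, the denominator is $4h_{xy}r_x(\sigma+\zeta)$. The mean of $1/(1-h_{xy}X_x(z)-h_{yx}s')$ over the unit circle is $1/(4h_{xy}r_x\sqrt{\zeta(1+\zeta)})$. Hence
$$
R_x-\mu_x(\sigma)=g_xR_x(s+S_x)+\frac1{2\pi}\sum_{y\sim x}\int_0^1\frac{\mu_y(\tau)\sqrt{\tau(1-\tau)}}{(\sigma+\zeta)\sqrt{\zeta(1+\zeta)}}\,d\tau.
$$
This extends to $\sigma=0$ by monotone convergence. It remains to subtract the two identities.
\end{proof}

\subsection{The pointed equation}\label{sec pointed}
For $x\sim y$ and $i,j\in\Z$, let
$$
p_n^{xy}(i,j)=[z^iw^j]\big(h_{xy}X_x(z)+h_{yx}X_y(w)\big)^n,\qquad L_{xy}(i,j)=\sum_{n\ge1}\frac{p^{xy}_n(i,j)}n,\qquad K_{xy}(i,j)=|i|L_{xy}(i,j).
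$$
Thus $p_n^{xy}$ describes a lazy nearest-neighbour walk on $\Z^2$ which survives each step with probability $\kappa_{xy}$. For functions $F=(F_x(i))$ on $G\times\Z$, set
$$
LF_x(i)=\sum_{y\sim x}\sum_{j\in\Z}L_{xy}(i,j)F_y(j),\qquad TF_x(i)=\frac{|i|}2LF_x(i),\qquad\langle F,F'\rangle=\sum_{x,i}F_x(i)F'_x(i).
$$
The operator $L$ is symmetric, and its entries increase with $u$. We show the dependence on $u$ by a superscript when needed.

\begin{proposition}\label{pointed}
For $u<u_c$, there is a positive function $f=f^u$ on $G\times\Z$, even and exponentially decaying in $i$ and non-decreasing in $u$, such that
\begin{equation}\label{eq f}
\partial_uW_x^{(\ell)}=\sum_{j\in\Z}P^x_\ell(j)f_x(j),\qquad f_x(0)=\lambda_x,\qquad f_x(i)=Tf_x(i)\quad\text{for }i\ne0.
\end{equation}
For each fixed $i\ne0$, we have $f_x(i)\asymp\chi$. Moreover, for $u_c/2\le u<u'<u_c$,
\begin{equation}\label{resolvent}
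\chi(u')-\chi(u)\asymp\big\langle f^{u'},(L^{u'}-L^u)f^u\big\rangle.
\end{equation}
\end{proposition}

\begin{proof}
Set $f_x(0)=\lambda_x$ and $f_x(i)=\frac{|i|}2\sum_k\frac1kP_k^x(i)\,\partial_uq_k^x$ for $i\ne0$. The first identity in \eqref{eq f} follows from \eqref{derivatives} and the chain rule. The last one is obtained by differentiating the second formula in \eqref{gasket}, since $\frac1k\binom{k+l-1}l=\frac1{k+l}\binom{k+l}k$.

By convexity, $\partial_uq^x_k\le q_k^{x*}/(u_c-u)$. Since $M^*_x(c^*_x)\ge0$, we have $q_k^{x*}\le(c_x^*)^{2-k}$ for $k\ge2$. As $P^x_k(i)\le c_x^k{\bf 1}_{k\ge|i|}$ and $c_x<c_x^*$, the function $f$ decays exponentially. The estimate $f_x(i)\asymp\chi$ follows from Lemma \ref{basic} and from
$$
\tfrac12r_x^{|i|}\,\partial_uq^x_{|i|}\le f_x(i)\le r_x^{-|i|}\,\partial_uW_x^{(|i|)}.
$$

Next, let
$$
E(u)=\sum_x\lambda_xLf_x(0)=\sum_x\sum_{y\sim x}\sum_{k+l\ge1}\frac1{k+l}\binom{k+l}kh_{xy}^kh_{yx}^l\,\lambda_xP_k^x(0)\,\partial_uW_y^{(l)}.
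$$
The series $u^2E(u)$ counts, with symmetry factors, unrooted coloured triangulations with an ordered pair of marked vertices in different clusters. To see this, cut along the unique ring which borders the cluster of the first vertex and separates it from the second. A triangulation with $N\ge3$ vertices has $6N-12$ oriented edges, and $N(N-1)/(6N-12)\le N$. Hence $E\preceq\chi/u$. The terms $(k,l)=(0,2)$ and \eqref{Z W} give $\chi\preceq CE$. So $E(u')-E(u)\asymp\chi(u')-\chi(u)$.

Finally, let $\Sigma=\sum_x\sum_{i\ne0}2f_x^u(i)f_x^{u'}(i)/|i|<\infty$. By \eqref{eq f} and symmetry, $\langle f^{u'},L^uf^u\rangle=E(u)+\Sigma$ and $\langle f^{u'},L^{u'}f^u\rangle=E(u')+\Sigma$. This proves \eqref{resolvent}.
\end{proof}

Let $\xi$ be a standard Cauchy variable.

\begin{lemma}\label{cauchy}
Let $i\ne0$. Then $\sum_jK_{xy}(i,j)\le\kappa_{xy}^{|i|}$. If $\{x,y\}$ is not critical, then $\sum_jK^*_{xy}(i,j)(1+|j|)$ decays exponentially in $|i|$. If it is critical, then $K^*_{xy}(i,\cdot)$ is a symmetric probability distribution and, for $s>0$,
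$$
\Big|\sum_{j>s}K^*_{xy}(i,j)-\P\big(|i|\sqrt{\alpha_{xy}}\,\xi>s\big)\Big|\lesssim\min\Big(\frac1{|i|},\frac{|i|}s\Big).
$$
\end{lemma}

\begin{proof}
By the cycle lemma, $\frac{|i|}np_n^{xy}(i,j)$ is the probability that the walk first reaches abscissa $i$ at time $n$, and does so at ordinate $j$. This requires $n\ge|i|+|j|$, which gives the first two claims.

For a critical edge there is no killing at $u_c$. By optional stopping, the characteristic function of $K_{xy}^*(i,\cdot)$ is $e^{-|i|\Upsilon(\phi)}$, where $\sinh(\Upsilon/2)=\sqrt{\alpha_{xy}}\,|\sin(\phi/2)|$. On $[-\pi,\pi]$, we have $\Upsilon(\phi)\asymp|\phi|$ and $\Upsilon(\phi)=\sqrt{\alpha_{xy}}|\phi|+O(|\phi|^3)$. Esseen's smoothing inequality on this interval gives the bound $1/|i|$. Since $1-e^{-|i|\Upsilon(\phi)}\lesssim|i\phi|$, both tails are $O(|i|/s)$.
\end{proof}

For a critical edge, we shall also use the standard estimates
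\begin{equation}\label{gauss}
p_n^*(i,j)\lesssim\frac1ne^{-(i^2+j^2)/(Cn)},\qquad\qquad p_n^*(i,j)\gtrsim\frac1n\quad\text{if $|i|,|j|\le\sqrt n$ and $n$ is large.}
\end{equation}
Their one-dimensional analogues hold for $P_\ell^{x*}(j)/(c_x^*)^\ell$, for every colour $x$.

\section{Proof of the main results}\label{sec proofs}
\subsection{Proof of Theorem \ref{th gamma} using Theorem \ref{th ADE}}\label{sec gamma}

\begin{proof}[Proof of Theorem \ref{th gamma} and of \eqref{gamma m}]
We shall compare the quantities
$$
\vp_x=c_x^*-c_x(u),\qquad\vp_H=\max_{x\in H}\vp_x,\qquad Y=Z^*-Z(u),\qquad\Delta=\frac1{\chi(u)}-\frac1{\chi^*}.
$$
Note that $\vp_x\gtrsim u_c-u$. Since $S_x$ and $r_x$ are at least $1-C\vp_x$ times their values at $u_c$, every edge of a critical component $H$ satisfies
\begin{equation}\label{killing}
0\le p_n^*-p_n^u\lesssim\min(1,n\vp_H)\,p_n^*.
\end{equation}

\emph{Step 1.} We first build test functions. Let $H$ be a critical component with at least one edge, so that $b=b_H\le1/3$. Let $v>0$ be its Perron vector, and let $T_H$ be the part of $T$ which comes from the edges of $H$. By Theorem \ref{th ADE}, there are numbers $\omega_x\in(0,1]$ such that $\alpha_{xy}=\omega_y^2/\omega_x^2$ on these edges. To an even function $\psi$ on $\R$ we associate $\psi^H_x(i)=v_x\psi(i/\omega_x){\bf 1}_{x\in H}$. If $\psi$ has finite total variation $V(\psi)$, then Lemma \ref{cauchy} and an integration by parts give
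\begin{equation}\label{test}
T_H^*\psi^H_x(i)=v_x\cos(\pi b)\,\E\psi(s\xi)+O\big(V(\psi)/|i|\big),\qquad s=|i|/\omega_x.
\end{equation}
For $\psi=\log(|\cdot|\vee1)$, the same holds with an error $O(\log(2|i|)/|i|)$. Recall that $\E\log|\xi|=0$ and that $\E|\xi|^{-\beta}=1/\cos(\pi\beta/2)$ for $0\le\beta<1$. Note also that modifying $\psi$ on $[-1,1]$ by an integrable function changes $\E\psi(s\xi)$ by $O(1/s)$. We set $\Lambda=\cos(\pi b)/\cos(3\pi/8)>1$.

\emph{Step 2.} Let us bound $f$ from above. On each component $H$ with an edge, let $\Psi=\psi^H$, where $\psi(s)=(|s|\vee1)^{-2b}-\frac12(|s|\vee1)^{-3/4}$. Then $\Psi_x(i)\asymp(1+|i|)^{-2b}$, and by \eqref{test},
$$
T_H^*\Psi_x(i)=\Psi_x(i)-\tfrac12(\Lambda-1)v_xs^{-3/4}+O(1/|i|).
$$
On a component $\{x\}$, let $\Psi_x(i)=(1+|i|)^{-2}$. The non-critical edges contribute exponentially small terms to $T^*\Psi$. Hence there is $J$ such that $T^*\Psi<\Psi$ for $|i|>J$.

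The ratio $f/\Psi$ tends to zero, so it has a maximum. Since $f\le T^*f$ for $i\neq0$, this maximum cannot be attained where $|i|>J$. By Proposition \ref{pointed}, and then by \eqref{eq f} and the Gaussian bound, we obtain for every component $H$, all $x\in H$ and all $\ell\ge1$,
\begin{equation}\label{upper}
f\lesssim\chi\Psi,\qquad\qquad\partial_uW_x^{(\ell)}\lesssim\chi\,(c_x^*)^\ell\ell^{-b_H}.
\end{equation}

\emph{Step 3.} Let $H$ have an edge. We show that for some $\delta\in(0,1)$, all $x\in H$ and $1\le|i|\le\delta\vp_H^{-1/2}$,
\begin{equation}\label{lower}
f_x(i)\gtrsim\chi\,|i|^{-2b}\quad\text{if }b>0,\qquad\qquad f_x(i)\gtrsim\chi\,\frac{\log(\vp_Hi^2)}{\log\vp_H}\quad\text{if }b=0.
\end{equation}
Let $N$ be large. If $b>0$, put $\eta=N^{-2b}$ and $\phi(s)=|s|^{-2b}-\eta$. If $b=0$, put $\eta=1/\log N$ and $\phi(s)=\eta\log(N/|s|)$. In both cases $\cos(\pi b)\,\E\phi(s\xi)\ge\phi(s)$, and $\phi(s)+|s|^{-3/4}\le-\eta/C$ for $|s|\ge2N$. Define
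$$
\psi(s)=\big(\phi(s)+|s|^{-3/4}\big)_+{\bf 1}_{|s|\ge1}.
$$
This function vanishes for $|s|\ge2N$, and $V(\psi)$ is bounded uniformly in $N$. For $1\le s\le2N$ we have $\P(|s\xi|\ge2N)\gtrsim s/N$, so taking the positive part increases the expectation by at least $\eta s/(CN)$. Thus, wherever $\psi^H>0$,
$$
T_H^*\psi^H_x(i)-\psi^H_x(i)\ge v_x(\Lambda-1)s^{-3/4}+\frac{\eta|i|}{CN}-\frac C{|i|}.
$$
This is at least $\eta|i|/(CN)$ for $|i|>J$, with $J$ independent of $N$.

On the other hand, $\psi(s)\lesssim\eta(N/|s|)^{3/4}$, so that \eqref{gauss} and \eqref{killing} yield
$$
(T_H^*-T_H^u)\psi^H_x(i)\lesssim\eta|i|N^{3/4}\sum_{n\ge1}\frac{\min(1,n\vp_H)}{n^{1+7/8}}\lesssim\frac{\eta|i|}N\,(\vp_HN^2)^{7/8}.
$$
Choose $N=\delta_0\vp_H^{-1/2}$ with $\delta_0$ small. Then $T_H^u\psi^H>\psi^H$ wherever $\psi^H>0$ and $|i|>J$, whereas $T_H^uf\le f$ there. So the maximum of $\psi^H/f$ is attained where $1\le|i|\le J$, and it is $O(1/\chi)$. Hence $f_x(i)\gtrsim\chi\,\phi(i/\omega_x)$ for $i\ne0$, which gives \eqref{lower} for $\delta$ small enough.

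\emph{Step 4.} We now estimate $\Delta$. Divide \eqref{resolvent} by $\chi(u)\chi(u')$ and let $u'\uparrow u_c$. By \eqref{upper},
\begin{equation}\label{Delta upper}
\Delta\lesssim\chi^{-1}\langle f,(L^*-L^u)\Psi\rangle\lesssim\langle\Psi,(L^*-L^u)\Psi\rangle.
\end{equation}
A non-critical edge contributes to the last expression at most a constant times $\log\frac{1-\kappa_{xy}}{1-\kappa^*_{xy}}\lesssim\vp_x+\vp_y$. By \eqref{gauss} and \eqref{killing}, an edge of a component $H$ with $b_H>0$ contributes at most a constant times
$$
\sum_{n\ge1}\min(1,n\vp_H)\,n^{-1-2b_H}\lesssim\vp_H^{2b_H}.
$$

Conversely, we claim that for every critical component $H$,
\begin{equation}\label{Delta lower}
\Delta\gtrsim\vp_H^{2b_H}\quad\text{if }b_H>0,\qquad\qquad\Delta\gtrsim1/|\log\vp_H|\quad\text{if }b_H=0.
\end{equation}
If $H=\{x\}$, then $b_H=1/2$. We take any $y\sim x$ and keep only the term $i=j=1$ in \eqref{resolvent}. The claim follows because $L_{xy}(1,1)$ contains the monomial $2h_{xy}^2h_{yx}S_xr_xr_y$.

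Otherwise, take an edge $\{x,y\}$ of $H$ with $\vp_x=\vp_H$, and let $B=\{(i,j):1\le|i|,|j|\le\delta\vp_H^{-1/2}\}$. For $A\ge1$ and $A\le n\vp_H\le2A$, we have $p_n^*(B)\gtrsim1/A$ by \eqref{gauss}, while $p_n^u(B)\le\kappa_{xy}^n\le e^{-h_{xy}A}$. Fixing $A$ large and summing over $n$, we get $\sum_B(L_{xy}^*-L_{xy}^u)\gtrsim1$. We restrict \eqref{resolvent} to $B$ and apply \eqref{lower} at $u$ and at $u'$. When $b_H=0$, the ratio of logarithms at $u'$ tends to $1$ on $B$. This proves \eqref{Delta lower}.

In particular, if no component is affine, then
\begin{equation}\label{Delta}
\Delta\asymp\max_H\vp_H^{2b_H}.
\end{equation}

\emph{Step 5.} Let us prove that
\begin{equation}\label{Y}
\vp_H^{a_H-b_H}\lesssim Y\quad\text{for every }H,\qquad\qquad Y\lesssim\vp_H^{a_H-b_H}\quad\text{if }b_H>0.
\end{equation}
Let $x\in H$ and let $\ell$ be even. Since $\nu_x$ is a positive measure on $[-c_x,c_x]$, Theorem \ref{th ADE} gives
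$$
W_x^{(2\ell)}(u)\le c_x^\ell\,W_x^{(\ell)}(u_c)\lesssim(c_x/c_x^*)^\ell\,W_x^{(2\ell)}(u_c).
$$
Take $\ell\sim A/\vp_x$ with $A$ large, so that $W_x^{(2\ell)}(u)\le\frac12W_x^{(2\ell)}(u_c)$. Integrating \eqref{upper} from $u$ to $u_c$ then gives $\ell^{-a_H}\lesssim Y\ell^{-b_H}$. This is the first bound.

For the second, take $\ell=\lfloor\delta^2/\vp_H\rfloor$. On the whole interval $[u,u_c)$, we have $P_\ell^x(j)\gtrsim(c_x^*)^\ell\ell^{-1/2}$ for $|j|\le\sqrt\ell$. By \eqref{eq f} and \eqref{lower}, or by the single term $j=1$ if $H=\{x\}$, we get $\partial_uW_x^{(\ell)}\gtrsim\chi\,(c_x^*)^\ell\ell^{-b_H}$ on this interval. Integrating gives $Y\ell^{-b_H}\lesssim\ell^{-a_H}$, as required.

\emph{Step 6.} Assume that no component is affine. By \eqref{Delta} and \eqref{Y}, we have $\Delta\asymp Y^{1/m}$. If $\chi^*<\infty$, then $Y\asymp u_c-u$, so that $\chi^*-\chi\asymp(u_c-u)^{1/m}$. If $\chi^*=\infty$, then $-Y'Y^{1/m}\asymp1$. Hence $Y\asymp(u_c-u)^{m/(m+1)}$ and $\chi\asymp(u_c-u)^{-1/(m+1)}$. This proves \eqref{gamma m}.

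\emph{Step 7.} Assume now that some component is affine. By \eqref{Delta lower}, we have $\Delta\gtrsim1/|\log(u_c-u)|$, and (iii) will follow from the reverse bound. Since $1/\chi\ge\Delta$, we get $Y\lesssim(u_c-u)|\log(u_c-u)|$. Let $\vp=\max_x\vp_x$. By \eqref{Y}, $\vp^2\lesssim Y$. So it suffices to show that $\Delta\lesssim1/|\log\vp|$.

Let $\Phi$ be obtained from $\Psi$ by adding $(\log(|\cdot|\vee1))^H$ for each affine component $H$. The resulting errors in Step 1 are $o(|i|^{-3/4})$, so we still have $T^*\Phi\le\Phi$ outside a finite set. Moreover, $L^*\Phi_x(0)<\infty$ by \eqref{gauss}. By symmetry of $L^u$ and \eqref{eq f},
$$
\langle f,(L^*-L^u)\Phi\rangle\le\sum_x\lambda_xL^*\Phi_x(0)+\sum_x\sum_{i\ne0}\frac2{|i|}f_x(i)\,(T^*\Phi-\Phi)_x(i)\lesssim\chi.
$$
Return to the middle term of \eqref{Delta upper}. By Step 4, the edges outside the affine components contribute at most a constant times a positive power of $\vp$. Consider an edge of an affine component. For $|j|\ge\vp^{-1/4}$ we have $\Psi_y(j)\lesssim\Phi_y(j)/|\log\vp|$, so these $j$ contribute $O(1/|\log\vp|)$. By \eqref{upper}, \eqref{gauss} and \eqref{killing}, the other $j$ contribute at most a constant times
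$$
\vp^{-1/4}\sum_{n\ge1}\min(1,n\vp)\,n^{-3/2}\lesssim\vp^{1/4}.
$$
This proves (iii).

\emph{Step 8.} It remains to show that $m=1$ implies $\chi^*=\infty$. If $m=1$, every component is a single vertex with $a_H=3/2$. Thus no edge is critical, and $M_x^*(c_x^*)>0$ for all $x$ by \eqref{moments}. Assume that $\chi^*<\infty$. We show that the series converge beyond $u_c$.

Write \eqref{gasket} as ${\bf q}=\Gamma(u,{\bf q})$, where ${\bf q}=(q_k^x)$ and each coordinate of $\Gamma$ is a power series with non-negative coefficients. Choose $\bar c_x>c_x^*$ such that $h_{xy}\bar c_x+h_{yx}\bar c_y<1$ on all edges. Set
$$
{\bf e}_k^x=\bar c_x^{\,-k},\qquad\vartheta=\max_{x\sim y}\frac{h_{xy}\bar c_x}{1-h_{yx}\bar c_y}<1.
$$
By \eqref{gasket} and \eqref{upper}, both ${\bf q}^*$ and $\dot{\bf q}=\partial_u{\bf q}(u_c)$ are $O({\bf e})$. By \eqref{jacobian} and the implicit function theorem, for some $\eta_0>0$ the systems \eqref{RS} with parameters $(u_c+\eta_0,{\bf q}^*+\eta_0{\bf e})$ have positive solutions with $S+2r<\bar c_x$. These solutions dominate the series $S,R$, which are obtained by iterating \eqref{RS} from zero. Since $\W^{(\ell)}\le tP_\ell(0)$ by \eqref{derivatives}, it follows that
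\begin{equation}\label{Gamma}
\Gamma(u_c+\eta_0,{\bf q}^*+\eta_0{\bf e})_k^x\lesssim\vartheta^k{\bf e}_k^x.
\end{equation}

Let $\Gamma_u$ and $\Gamma_{\bf q}$ be the derivatives of $\Gamma$ at $(u_c,{\bf q}^*)$. Then $\dot{\bf q}=\Gamma_u+\Gamma_{\bf q}\dot{\bf q}$, and all coordinates of $\Gamma_u$ are positive. By \eqref{Gamma}, we have $\Gamma_{\bf q}{\bf e}\le{\bf e}/2$ except at finitely many coordinates. Hence $\Gamma_{\bf q}{\bf e}\le{\bf e}/2+A\Gamma_u$ for some $A>0$. The vector ${\bf w}=(A+1)\dot{\bf q}+{\bf e}$ is $O({\bf e})$ and satisfies $\Gamma_u+\Gamma_{\bf q}{\bf w}\le{\bf w}-{\bf e}/2$. Using \eqref{Gamma} to bound the terms of higher order, we get for small $\eta>0$,
$$
\Gamma(u_c+\eta,{\bf q}^*+\eta{\bf w})\le{\bf q}^*+\eta({\bf w}-{\bf e}/2)+C\eta^2{\bf e}\le{\bf q}^*+\eta{\bf w}.
$$
But ${\bf q}(u_c+\eta)$ is the increasing limit of the iterates of $\Gamma(u_c+\eta,\cdot)$ started from zero. It is therefore finite, which contradicts Lemma \ref{basic}.
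\end{proof}

\subsection{Proof of Theorem \ref{th ADE}}\label{sec ADE}

We use two classical facts about the Laplace transform of a function $F\ge0$ on $\R_+$. By Landau's theorem, its abscissa of convergence $w_0$ is a singular point. The second fact is the Ikehara--Delange theorem \cite{Del54}. Suppose that $F$ is non-decreasing, that $w_0>0$, and that the transform extends meromorphically to a neighbourhood of $\{\Re w\ge w_0\}$ with a single pole, at $w_0$ and of order $k+1$. Then $F(t)\sim Ct^ke^{w_0t}$ for some $C>0$.

\begin{proof}[Proof of Theorem \ref{th ADE}]
We work at $u=u_c$. Since $\nu_x$ is supported in $(-c_x,c_x]$, the asymptotic formula will follow from \eqref{moments} and Laplace's method once we know that, for $x\in H$,
\begin{equation}\label{mu asymptotics}
\mu_x(\sigma)\mathop{\sim}_{\sigma\to0}C'_x\,\sigma^{a_H-3/2}\,|\log\sigma|^{k_H},\qquad C'_x>0.
\end{equation}
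The right-hand side of \eqref{WH} is positive and non-increasing in $\sigma$. If $H=\{x\}$, it is also bounded. Then \eqref{mu asymptotics} holds with $a_H=3/2$ if $\mu_x(0)>0$, and with $a_H=5/2$ otherwise. This is the claim for $\mathsf A_1$. From now on, $H$ has an edge, and we write $x\approx y$ for the edges of $H$.

\emph{Step 1.} We first take the Mellin transform of \eqref{WH}. If $x\approx y$, then $\zeta_{xy}(\tau)=\alpha_{xy}\tau$, and the corresponding integrand is
$$
\frac{\mu_y(\tau)}\tau\,\frac{\alpha_{xy}^{-3/2}}{\sigma+\alpha_{xy}\tau}\,\sqrt{\frac{1-\tau}{1+\alpha_{xy}\tau}}.
$$
Hence $\int_0^1\mu_y(\tau)\,d\tau/\tau<\infty$, and $\mu_y(0)=0$ for all $y\in H$. In particular, $\mu_y(\sigma)/\sigma$ is positive and non-increasing. The square root is $1+O(\tau)$, so there are bounded functions $B_x$ such that
$$
\frac{\mu_x(\sigma)}\sigma=B_x(\sigma)+\frac1{2\pi}\sum_{y\approx x}\alpha_{xy}^{-3/2}\int_0^1\frac{\mu_y(\tau)}\tau\,\frac{d\tau}{\sigma+\alpha_{xy}\tau}.
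$$
For $\zeta>0$, $|\Re z|<1$ and $z\ne0$,
$$
\int_0^1\frac{\sigma^{-z}}{\sigma+\zeta}\,d\sigma=\frac{\pi\zeta^{-z}}{\sin\pi z}-\frac1z+\int_1^\infty\frac{\zeta\sigma^{-z-1}}{\sigma+\zeta}\,d\sigma.
$$
Define $\hat\mu_x(z)=\int_0^1\mu_x(\sigma)\sigma^{-z-1}d\sigma$ and $A_{xy}(z)=\alpha_{xy}^{-3/2-z}{\bf 1}_{x\approx y}$. For $-1<\Re z<0$, we obtain
\begin{equation}\label{mellin}
\big(2\sin(\pi z)\,\mathrm{Id}-A(z)\big)\hat\mu(z)=U(z).
\end{equation}
Here $U$ is holomorphic on $|\Re z|<1$. It is bounded on $[0,1)$, since $\int_0^1B_x(\sigma)\sigma^{-z}d\sigma=O(1/(1-z))$ there. The matrix in \eqref{mellin} is invertible when $|\Im z|$ is large. Thus $\hat\mu$ extends meromorphically to $\Re z<1$.

\emph{Step 2.} Let $\theta\ge0$ be the abscissa of convergence of $\sum_{x\in H}\hat\mu_x$. Suppose that $\theta\ge1$. Since $\mu_x(\sigma)\gtrsim\sigma$, we have $\hat\mu_x(z)\to\infty$ as $z\uparrow1$. The sum of the coordinates of the left-hand side of \eqref{mellin} then tends to $-\infty$, which is impossible.

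So $\theta<1$, and by Landau's theorem $\hat\mu$ has a pole at $\theta$, of some order $k+1$. The vector
$$
w=\lim_{z\uparrow\theta}(\theta-z)^{k+1}\hat\mu(z)
$$
is non-negative and non-zero, and $A(\theta)w=2\sin(\pi\theta)w$ by \eqref{mellin}. Since $H$ is connected, all its coordinates are positive.

\emph{Step 3.} We can now identify $H$. For $x\approx y$, let $\vartheta_{xy}=A_{xy}(\theta)w_y/w_x$. Then $\vartheta_{xy}\vartheta_{yx}=1$ and $\sum_{y\approx x}\vartheta_{xy}=2\sin\pi\theta$. Let $v$ be the unit Perron vector of $H$. Summing over the edges of $H$,
\begin{equation}\label{perron}
2\ge2\sin\pi\theta=\sum_{\{x,y\}}\big(v_x^2\vartheta_{xy}+v_y^2\vartheta_{yx}\big)\ge\sum_{\{x,y\}}2v_xv_y.
\end{equation}
The last sum is the spectral radius of $H$. Hence $H$ is a Dynkin or an affine diagram.

If $H$ is a cycle, then $v$ is constant and equality holds in \eqref{perron}, so that $\vartheta_{xy}=1$ on all edges. The product of the $\alpha_{xy}$ along the cycle is then $1$, which is the last assertion of the theorem. Otherwise $H$ is a tree. In both cases, $\alpha_{xy}=\omega_y^2/\omega_x^2$ for some $\omega>0$. Thus $A(z)$ is conjugate to the adjacency matrix of $H$ by a diagonal matrix which is entire in $z$. By the Perron--Frobenius theorem, $\sin\pi\theta=\cos\pi b_H$, that is, $\theta=1/2\pm b_H$.

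\emph{Step 4.} The adjacency matrix is diagonalisable, with eigenvalues in $[-2\sin\pi\theta,2\sin\pi\theta]$. On the line $\Re z=\theta$, we have $|\sin\pi z|>\sin\pi\theta$ for $z\ne\theta$. So $\theta$ is the only pole of $\hat\mu$ on this line. Its order is at most the order of the zero of $\sin\pi z-\sin\pi\theta$ at $\theta$, which is one if $b_H>0$ and two if $b_H=0$. Since $w>0$, every coordinate of $\hat\mu$ has a pole of order exactly $k+1$.

Finally, $t\mapsto e^t\mu_x(e^{-t})$ is non-decreasing, with Laplace transform $\hat\mu_x(1-\cdot)$ and abscissa $1-\theta>0$. The Ikehara--Delange theorem gives \eqref{mu asymptotics} with $a_H=\theta+3/2$ and $k_H=k$.
\end{proof}

\section{Realisation of the exponents}\label{sec examples}
In this section we prove Theorem \ref{th examples}. We first introduce a family of models for which our two equations become scalar.

\subsection{Models with Perron weights}
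Let $H$ be a Dynkin or affine diagram with at least one edge. Let $v$ be its Perron vector, and let $n=2\cos\pi b_H$ now denote the corresponding eigenvalue. Let $G$ be the Cartesian product of $H$ with the complete graph on $d+1\ge1$ vertices. Fix $g\ge0$ and $h\ge1$, with $h>1$ if $d\ge1$.

We adapt the weights of \cite{Pas87,Kos89}. Regarding $v$ as a function on $G$, we set $\lambda_x=v_x$ and $g_x=gv_x^{-1/2}$. We take $h_{xy}=hv_x^{-1/2}$ along the edges of the copies of $H$, and $h_{xy}=v_x^{-1/2}$ along the other edges. By Euler's formula, the solution of \eqref{gasket} is $W_x^{(\ell)}=v_x^{1+\ell/2}W^{(\ell)}$, where
$$
W^{(\ell)}=\W^{(\ell)}(u,{\bf q}),\qquad q_k=g{\bf 1}_{k=3}+\sum_{l\ge0}\binom{k+l-1}l\big(nh^{k+l}+d\big)W^{(l)}.
$$
Likewise $S_x=v_x^{1/2}S$, $r_x=v_x^{1/2}r$, $\mu_x=v_x\mu$ and $f_x=v_xf$. We have $2hc^*\le1$. The critical components are the copies of $H$ if equality holds, and single vertices otherwise. They all have the same exponent $a$. By Step 8 of Section \ref{sec gamma},
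\begin{equation}\label{trichotomy}
2hc^*=1\qquad\text{or}\qquad a=5/2\qquad\text{or}\qquad\chi^*=\infty.
\end{equation}

For the two kinds of edges, the function $\zeta$ in \eqref{WH} equals $\zeta_0+\tau$ and $\zeta_0'+\tau$, where $\zeta_0=(1-2hc^*)/(4hr^*)$ and $\zeta_0'=(1-2c^*)/(4r^*)$. The pointed equation reads $f(0)=1$ and $f=Tf$ away from $0$, with $T=\frac n2K+\frac d2K'$. By Lemma \ref{cauchy},
\begin{equation}\label{T1}
\sum_jT(i,j)\le\frac n2+\frac d2h^{-|i|}\qquad\text{for }i\ne0,
\end{equation}
and the inequality is strict if $u<u_c$. Let $I=\int_0^1\mu(\sigma)\sigma^{-3/2}d\sigma$. We have $I\ge\pi u_c/8$. By \eqref{mu asymptotics}, $I$ is finite if and only if $a>2$.

\begin{proposition}\label{family}
These models have the following properties.
\begin{enumerate}
\item[(i)] If $n+d/h\le2$, then $\chi^*<\infty$.
\item[(ii)] If $a>2$, then $\big(1-\frac n2-\frac d2(1+\zeta_0')^{-5/2}\big)I<8g(r^*)^3$.
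\item[(iii)] Let $(g,h)$ run over a segment on which $g$ is everywhere zero or everywhere positive. Then $S^*$ and $r^*$ are continuous, and $I$ is lower semicontinuous.
\item[(iv)] If moreover $n<2$ and $h>1$ on this segment, then $\{\chi^*=\infty\}$ is closed.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{T1}, the maximum of $f$ is attained at $0$. Hence $\chi\asymp f(1)\le1$.

(ii) Here $\mu(0)=0$. Integrate \eqref{WH} against $\sigma^{-1/2}$, and use
$$
\int_0^1\frac{d\sigma}{\sqrt\sigma\,(\sigma+\zeta)}<\frac\pi{\sqrt\zeta},\qquad\qquad\frac{\tau^2}{(\zeta_0+\tau)^2(1+\zeta_0+\tau)^{1/2}}\le(1+\zeta_0)^{-5/2}\le1,
$$
together with the same bound for $\zeta_0'$.

(iii) Multiplying $g$ and $h$ by factors in $[1/t,t]$ changes $[u^N]Z$ by a factor in $[t^{-2N},t^{2N}]$. So $u_c$ is continuous. Since $\sqrt u\le r\le1/4$, the constants in the proofs of Lemma \ref{basic} and Proposition \ref{pointed} are then uniform on the segment.

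For an edge of $H$, the series $L(1,1)$ contains the term $h^2R$. Moreover, $\partial_uR\ge R\,\partial_uq_2\gtrsim\chi$. Hence \eqref{resolvent} gives $1/\chi\gtrsim Y$, so that $Y\lesssim(u_c-u)^{1/2}$ uniformly on the segment. Thus $W^{(\ell)}(u_c)$ is the uniform limit, as $t\uparrow1$, of the continuous functions $W^{(\ell)}(tu_c)$. Consequently $\nu^*$ is weakly continuous.

By \eqref{WH}, we have $\mu(\sigma)\ge nu_c\sigma/(16(2+\zeta_0)^3)$. So the density of $\nu^*$ in the variable $\sigma$ is at least a constant times $\sigma^{3/2}(1-\sigma)^{1/2}$, uniformly on the segment. The endpoints $S^*\pm2r^*$ of its support are therefore continuous. Finally, $I$ is the integral of $\frac\pi8\sigma^{-2}(1-\sigma)^{-1/2}$ against a weakly continuous measure, so it is lower semicontinuous.

(iv) Consider a point of the segment where $\chi^*<\infty$, and let $F=\lim_{u\uparrow u_c}f^u$. No component is affine, so $F(i)\to0$ by \eqref{upper}. Let $\widehat T$ be the operator $T^*$ with the column $j=0$ removed, and let $\Theta=1+AF$. For $i\ne0$,
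$$
\Theta(i)-\widehat T\Theta(i)\ge1-\frac n2-\frac d2h^{-|i|}+A(F-\widehat TF)(i),\qquad(F-\widehat TF)(i)=T^*(i,0)>0.
$$
For $A$ large, the right-hand side of the first inequality is at least some $2\eta>0$ for all $i\ne0$.

Now keep $F$ and $A$ fixed, and move the parameters. Erasing the lazy steps shows that $K^*$ and $K'^*$ are hitting distributions of the simple random walk on $\Z^2$, with survival probabilities $1/(1+\zeta_0)$ and $1/(1+\zeta_0')$ per step. By (iii), their entries are continuous. They are dominated by the hitting distribution $K_0$ without killing, and $K_0F(i)\to0$ as $|i|\to\infty$. So $\widehat TF$ is continuous in the supremum norm, and $\Theta-\widehat T\Theta\ge\eta$ for nearby parameters.

For such parameters and $u<u_c$, evaluate $f=Tf$ at a point where $f/\Theta$ is maximal on $\Z\setminus\{0\}$. This gives $\eta\max(f/\Theta)\le(n+d)/2$. Hence $\chi^*<\infty$.
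\end{proof}

\subsection{Examples}
The three constructions below together prove Theorem \ref{th examples}.

\subsubsection{Dense models}
Take $d=0$, $g=0$ and $h=1$. By Proposition \ref{family} (i) and (ii), we have $\chi^*<\infty$ and $a\le2$. By \eqref{trichotomy}, the diagram $H$ is critical, with $a=2-b_H$. If $H$ is affine, then $\gamma=0$. If $H=\mathsf A_k$ with $k\ge2$, then $\gamma=-1/k$ by \eqref{gamma m}.

\subsubsection{Dilute models}
Let $H$ be a Dynkin diagram, and take $d=0$, $h=1$ and $g\in[g_0,3]$ with $g_0>0$. Again $\chi^*<\infty$, so the sets $\mathcal A=\{2c^*=1\}$ and $\mathcal B=\{a>2\}$ cover the segment. By (ii), $\mathcal B=\{(1-n/2)I\le8g(r^*)^3\}$. Hence both sets are closed by (iii).

Since $I\ge\pi u_c/8$, $r^*\le1/4$ and $u_c$ is non-increasing in $g$, we have $g_0\notin\mathcal B$ if $g_0$ is small. Since $gc^*\le1-M^*(c^*)\le1$, we have $3\notin\mathcal A$. In particular, at $g=3$ the components are of type $\mathsf A_1$ with $a=5/2$.

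By connectedness, $\mathcal A$ meets $\mathcal B$. At a common point, $H$ is critical with $a=2+b_H$, and $\gamma=-b_H$. For $\mathsf A_3$ and $\mathsf D_4$, we obtain the values $-1/4$ and $-1/6$ predicted for the tricritical Ising and tricritical three-state Potts models.

\subsubsection{Positive exponents}
Let $H$ be a Dynkin diagram. Take $g=0$, a large integer $d$, and $h\in[6/5,d/(2-n)]$. The pointed equation gives $f(1)\ge dr^2f(1)$, so that $r\le d^{-1/2}$. As $1-2c^*\ge1/6$, we get $\zeta_0'\ge\sqrt d/24$. For $d$ large, (ii) therefore excludes $a>2$ on the whole segment.

By \eqref{trichotomy}, the sets $\mathcal A=\{2hc^*=1\}$ and $\mathcal B=\{\chi^*=\infty\}$ cover the segment. They are closed by (iii) and (iv). The right endpoint is not in $\mathcal B$, by (i).

We claim that the left endpoint is not in $\mathcal A$. Let $h=6/5$. By \eqref{RS} and \eqref{Q}, which is valid for all $u\le u_c$,
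$$
S=[z^0]\int\Big(\frac{nh}{1-hX(z)-hs}+\frac d{1-X(z)-s}\Big)\nu(ds).
$$
The measure $\nu$ has mass $u$. For $|z|=1$, the three numbers $S$, $s$ and $X(z)$ lie within $4d^{-1/2}$ of $c$. Thus, uniformly as long as $c\le2/5$,
$$
du=c(1-2c)+O(d^{-1/2}).
$$
The function $c$ increases continuously from $0$ with $u$, whereas $c(1-2c)$ is smaller at $2/5$ than at $1/4$. For $d$ large, it follows that $c^*<2/5$, so that $2hc^*<1$.

At $h=6/5$, the components are therefore of type $\mathsf A_1$ with $a=3/2$, and $\gamma=1/2$. By connectedness, $\mathcal A$ meets $\mathcal B$. At a common point, the copies of $H$ are critical with $a=2-b_H$, and $\chi^*=\infty$. Then \eqref{gamma m} gives $\gamma=b_H$. Taking $H=\mathsf A_{k-1}$ yields $\gamma=1/k$ for every $k\ge3$.

\end{document}
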